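\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=2.4em,label=\textup{(\roman*)}}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\tr}{tr}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathscr{M}}
\newcommand{\VV}{\mathscr{V}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\WP}{\omega_{\mathrm{WP}}}
\newcommand{\ddc}{dd^{c}}

\begin{document}
\title[Purity and simultaneous resolution]
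{Purity for families of canonically polarised manifolds\\ with an application to simultaneous resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Purity, stable family, Weil--Petersson metric, discriminant, rational surface singularity, Artin component}
\subjclass[2020]{Primary 14D06, 14J10; Secondary 14B07, 32Q20}

\begin{abstract}
A family of canonically polarised manifolds, given outside a subset of codimension two in a smooth complex variety, extends to a stable family with log terminal fibres. For surfaces the extension is smooth, so Moret-Bailly's purity theorem for curves holds in dimension two. As a consequence we determine the normal surface singularities which have a smoothing over a smooth base with discriminant of codimension at least two.
\end{abstract}
\maketitle

\section{Introduction}
We prove that families of smooth surfaces with ample canonical bundle extend across subsets of codimension two in a smooth base. In higher dimensions we show that the extension still exists if log terminal fibres are allowed. The results give a complete description of the failure of purity of the discriminant for normal surface singularities.

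The model for statements of this kind is the Zariski--Nagata theorem on finite \'etale covers. A.\ Grothendieck proved the analogue for abelian schemes in characteristic zero \cite{Gro}, and L.\ Moret-Bailly the analogue for smooth curves \cite{MB}. A.\ J.\ de Jong and F.\ Oort generalised the latter to stable curves \cite{dJO}. The question is what happens for fibres of higher dimension. D.\ Abramovich and A.\ Vistoli gave a general purity lemma \cite[2.4.1]{AV}, but it assumes that the map to the coarse moduli space extends. Hyperbolicity of the moduli of canonically polarised manifolds is known in several forms, by work of E.\ Viehweg and K.\ Zuo \cite{VZ}, W.-K.\ To and S.-K.\ Yeung \cite{TY}, and Y.\ Deng, S.\ Lu, R.\ Sun and Zuo \cite{DLSZ}. These theorems concern curves which meet the locus of smooth varieties. The exceptional curves in a resolution of the moduli map could lie in the boundary, where rational curves are plentiful. To our knowledge the extension problem has been open already for surfaces.

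Let \(S\) be a smooth complex variety and \(Z\subset S\) a closed subset of codimension at least two. Theorem \ref{thm.main} states that every family of canonically polarised manifolds over \(S\setminus Z\) extends, without modification of the base, to a stable family over \(S\), and that the new fibres are Kawamata log terminal (klt). In dimension two it gives:

\begin{cor}\label{cor.A}
A smooth projective family of surfaces with ample canonical bundle over \(S\setminus Z\) extends uniquely to a family of the same kind over \(S\).
\end{cor}

The corresponding statement is false in every dimension \(n\geq5\); see Example \ref{ex.grass}. We do not know whether singular fibres can occur for \(n=3,4\).

Our application concerns discriminants. For a smoothing of an isolated complete intersection singularity the discriminant is a hypersurface. For other singularities it can be smaller. For instance, the maximal minors of
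\[
\begin{pmatrix} x_{0}&x_{1}+s&x_{2}+t\\ x_{1}&x_{2}&x_{3}\end{pmatrix}
\]
define a deformation of the cone over the twisted cubic in which all fibres with \((s,t)\neq(0,0)\) are smooth. The total space is the cone over \(\PP^{1}\times\PP^{2}\), and its small resolution resolves the family simultaneously. J.\ Wahl's description of the discriminant of the Artin component \cite{Wah} gives such an example for every rational surface singularity without \((-2)\)-curves. We show that there are no others (Theorem \ref{thm.surf}). If a smoothing of a normal surface singularity over a smooth base has discriminant of codimension at least two, then the singularity is rational, it has no \((-2)\)-curves, and the family has a simultaneous resolution. Theorem \ref{thm.local} is a version in all dimensions.

The proof starts from the Schwarz lemma of To and Yeung. Most discs in \(S\) miss \(Z\), so the Weil--Petersson form is bounded near \(Z\). It is the curvature of a metric on the CM line bundle, and this metric is then bounded as well. We deduce that the CM line bundle has degree zero on the exceptional curves of a resolution of the moduli map. Since it is ample by a theorem of Zs.\ Patakfalvi and C.\ Xu \cite{PX}, the moduli map is a morphism. The same bound, inserted in B.\ Berndtsson's curvature formula \cite{Be}, excludes fibres which are not klt.

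Section \ref{sec.prel} collects the facts we need about stable families, Deligne pairings and K\"ahler--Einstein metrics. Section \ref{sec.curve} contains the estimates for degenerations over a curve. The main theorem is proved in Section \ref{sec.main}, and Section \ref{sec.app} treats deformations of singularities.

\section{Preliminaries}\label{sec.prel}
\subsection{Stable families}
We work over \(\CC\). Base varieties are irreducible.

\begin{defn}
A \emph{family of canonically polarised manifolds} is a smooth projective morphism with connected fibres and relatively ample canonical bundle. A \emph{stable variety} is a connected, projective, semi-log canonical scheme with ample canonical class. A \emph{stable family} over a normal variety \(T\) is a flat projective morphism \(Y\to T\) with stable fibres such that \(K_{Y/T}\) is \(\mathbb{Q}\)-Cartier.
\end{defn}

In a stable family the reflexive powers \(\omega_{Y/T}^{[m]}\) are flat over \(T\) and commute with base change. If \(T\) is a smooth curve and the general fibre is smooth, then \(Y\) is normal and \((Y,Y_{t})\) is log canonical for all \(t\). See \cite[Chapters 2 and 3]{Kol23}.

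\begin{thm}\label{thm.moduli}
Fix \(n\geq1\) and \(v>0\).
\begin{enumerate}
\item \textup{(\cite[Chapter 8]{Kol23}, \cite{Fuj})} Stable families with fibres of dimension \(n\) and volume \(K^{n}=v\) are classified by a proper Deligne--Mumford stack \(\MM\) with projective coarse moduli space \(M\).
\item \textup{(\cite{PX})} If \(Y\to C\) is such a family over a smooth projective curve and \(C\to M\) is not constant, then \(K_{Y/C}^{n+1}>0\).
\end{enumerate}
\end{thm}

The diagonal of \(\MM\) is finite. Hence an isomorphism between two stable families over a dense open subset of a normal variety extends uniquely to the whole variety. We refer to this as \emph{separatedness}.

\subsection{Deligne pairings}\label{ss.del}
Put \(\ddc=\frac{i}{2\pi}\partial\bar\partial\). Let \(g\colon Y\to T\) be a flat projective morphism of varieties of relative dimension \(n\) and \(L\) a line bundle on \(Y\). We write \(\langle L\rangle\) for the Deligne pairing of \(n+1\) copies of \(L\); see \cite[\S1]{Zh}. It is a line bundle on \(T\) which commutes with base change, and its degree is \(L^{n+1}\) if \(T\) is a smooth projective curve.

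A smooth hermitian metric on \(L\) with curvature form \(\alpha\) induces, fibre by fibre, a metric on \(\langle L\rangle\). This metric is continuous on all of \(T\) by A.\ Moriwaki's theorem \cite{Mor}. Where \(T\) and \(g\) are smooth, it is smooth with curvature \(g_{*}\alpha^{n+1}\). If the squared norm on \(L\) is multiplied by \(e^{-w}\), then \(-\log\|\cdot\|^{2}\) on the fibre \(\langle L\rangle_{t}\) increases by
\begin{equation}\label{eq.change}
\sum_{j=0}^{n}\int_{Y_{t}}w\,\alpha^{j}\wedge(\alpha+\ddc w)^{n-j}.
\end{equation}

\subsection{K\"ahler--Einstein metrics in families}\label{ss.KE}
A volume form \(\nu\) on a complex manifold is a hermitian metric on the canonical bundle. Its curvature is \(\ddc\log\nu\), and an \(m\)-canonical form \(\sigma\) has squared length \(|\sigma|^{2}/\nu^{m}\). By the Aubin--Yau theorem a canonically polarised \(n\)-fold has a unique volume form with \(\ddc\log\nu>0\) and \((\ddc\log\nu)^{n}=\nu\). Its total mass is \(v=K^{n}\).

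Let \(g\colon Y\to T\) be a family of canonically polarised manifolds over a complex manifold. The forms \(\nu_{t}\) define a smooth metric on \(\omega_{Y/T}\). Let \(\rho\) be its curvature on \(Y\). The \emph{Weil--Petersson form} is \(\WP=g_{*}\rho^{n+1}\). We call the induced metric on \(\langle\omega_{Y/T}^{m}\rangle\) the \emph{K\"ahler--Einstein metric}. Its curvature is \(m^{n+1}\WP\).

Suppose \(T\) is a disc with coordinate \(t\). Let \(\xi\) be the lift of \(\partial/\partial t\) which is \(\rho\)-orthogonal to the fibres and let \(\gamma\) be its squared \(\rho\)-length. The restriction \(A\) of \(\bar\partial\xi\) to a fibre is the harmonic Kodaira--Spencer form. G.\ Schumacher \cite{Sch} proved that, up to normalising constants, \((1+\Box)\gamma=|A|^{2}\) on each fibre. It follows that \(\gamma\geq0\), and that the three functions
\begin{equation}\label{eq.three}
\frac{\WP}{i\,dt\wedge d\bar t},\qquad \int_{Y_{t}}\gamma\,\nu_{t},\qquad \|A\|^{2}=\int_{Y_{t}}|A|^{2}\nu_{t}
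\end{equation}
agree up to positive factors which depend only on \(n\). In particular \(\WP\geq0\).

For \(m\geq2\) give the vector bundle \(g_{*}\omega_{Y/T}^{m}\) the metric \(\|\sigma\|_{t}^{2}=\int_{Y_{t}}|\sigma|^{2}\nu_{t}^{1-m}\), and let \(\Theta\) be its curvature in the direction \(\partial/\partial t\). Berndtsson's formula \cite[Theorem 1.2]{Be}, see also \cite{Sch}, expresses \((\Theta\sigma,\sigma)\) as a positive multiple of \(\int\gamma|\sigma|^{2}\nu_{t}^{1-m}\) plus the term \(((1+\Delta')^{-1}(A\lrcorner\sigma),A\lrcorner\sigma)\). The Laplacian \(\Delta'\) is non-negative, so
\begin{equation}\label{eq.bern}
0\leq(\Theta\sigma,\sigma)\leq C\int_{Y_{t}}(\gamma+|A|^{2})|\sigma|^{2}\nu_{t}^{1-m}\leq C'\,\|A\|^{2}\sup_{Y_{t}}\frac{|\sigma|^{2}}{\nu_{t}^{m}}
\end{equation}
with constants depending only on \(n\) and \(m\).

We use the theorem of To and Yeung in the following form.

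\begin{prop}[{\cite{TY}}]\label{prop.schwarz}
There is a constant \(C(n,v)\) such that every family of canonically polarised manifolds of dimension \(n\) and volume \(v\) over the disc \(|t|<R\) satisfies \(\|A\|^{2}\leq C(n,v)/R^{2}\) at \(t=0\).
\end{prop}
\begin{proof}
We may assume that \(A\) is not identically zero. Let \(A_{l}\) be the harmonic projection of the \(l\)-th wedge power of \(A\), a \((0,l)\)-form with values in \(\bigwedge^{l}T_{Y_{t}}\). Outside a discrete subset of the disc, the Kodaira--Spencer class is non-zero and the dimensions of the spaces \(H^{l}(Y_{t},\bigwedge^{l}T_{Y_{t}})\) are constant. There \cite[Theorem 1 and its proof]{TY} applies. It gives positive constants \(N\), \(c\), \(a_{1},\dots,a_{n}\), depending only on \(n\) and \(v\), such that
\[
h=\Bigl(\sum_{l=1}^{n}a_{l}\|A_{l}\|^{2N/l}\Bigr)^{1/N}
\quad\text{satisfies}\quad
\frac{\partial^{2}\log h}{\partial t\,\partial\bar t}\geq c\,h .
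\]
Harmonic projection does not increase \(L^{2}\)-norms, so \(h\) is locally bounded on the whole disc. Therefore \(\log h\) extends as a subharmonic function and the inequality holds on the disc in the sense of distributions. The Ahlfors--Schwarz lemma \cite[3.2]{Dem} gives \(h\leq 2c^{-1}R^{2}(R^{2}-|t|^{2})^{-2}\). Finally \(a_{1}^{1/N}\|A\|^{2}\leq h\), and \(\|A\|^{2}\) is continuous.
\end{proof}

\section{Degenerations over a curve}\label{sec.curve}
In this section \(g\colon Y\to B\) is a stable family over a smooth curve, and \(g\) is smooth over the complement of a point \(0\in B\). Let \(t\) be a local coordinate at \(0\). All estimates are for small \(t\neq0\), and \(C\) and \(c\) denote positive constants independent of \(t\).

Fix \(m\geq2\) such that \(L=\omega_{Y/B}^{[m]}\) is invertible, relatively very ample and without higher cohomology on the fibres. After shrinking \(B\), choose a basis \(\sigma_{0},\dots,\sigma_{N}\) of \(g_{*}L\). Then
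\[
\mu_{t}=\Bigl(\sum_{j}|\sigma_{j}|^{2}\Bigr)^{1/m}
\]
is a volume form on the smooth locus of \(Y_{t}\), also for \(t=0\). The corresponding metric on \(L\) is the Fubini--Study metric of the embedding \(Y\subset\PP^{N}\times B\). We denote its curvature by \(m\alpha\). For \(t\neq0\) write \(\nu_{t}=e^{u_{t}}\mu_{t}\), so that
\begin{equation}\label{eq.MA}
(\alpha+\ddc u_{t})^{n}=e^{u_{t}}\mu_{t}\quad\text{on }Y_{t}.
\end{equation}

Sharper estimates than the next two are known; see E.\ Di Nezza, V.\ Guedj and H.\ Guenancia \cite{DGG} and J.\ Song, J.\ Sturm and X.\ Wang \cite{SSW}. The versions we need follow from the maximum principle.

\begin{lem}\label{lem.u}
The potentials \(u_{t}\) have the following properties.
\begin{enumerate}
\item \(u_{t}\leq C\).
\item For every \(\varepsilon>0\) there is a constant \(C_{\varepsilon}\) with \(u_{t}\geq\varepsilon\log|t|-C_{\varepsilon}\).
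\end{enumerate}
\end{lem}
\begin{proof}
(i) Near a point of \(Y_{0}\) where, say, \(\sigma_{0}\) generates \(L\), put \(x_{j}=\sigma_{j}/\sigma_{0}\). On the fibres \(\alpha^{n}\leq C\sum_{I}|dx_{I}|^{2}\), where \(dx_{I}\) runs through the wedge products of \(n\) of the \(dx_{j}\). The \(m\)-th power of \(dx_{I}\) is a section of \(L\) on the smooth locus of \(g\). The complement of this locus has codimension at least two in the normal variety \(Y\), so the section is regular. By compactness of \(Y_{0}\) we get \(\alpha^{n}\leq C\mu_{t}\) on \(Y_{t}\). At a maximum point of \(u_{t}\), equation \eqref{eq.MA} gives \(e^{u_{t}}\mu_{t}\leq\alpha^{n}\).

(ii) Choose a resolution \(p\colon W\to Y\) which is an isomorphism over \(B\setminus\{0\}\), such that the reduced central fibre \(E=\sum E_{k}\) has simple normal crossings and there is an effective divisor \(F\) supported on \(E\) with \(-F\) ample over \(Y\). We work in a relatively compact neighbourhood of \(E\). Let \(s_{F}\) and \(s_{k}\) be the canonical sections of \(\OO(F)\) and \(\OO(E_{k})\), and choose hermitian metrics on these line bundles.

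The form \(\theta=p^{*}\alpha+\ddc|t|^{2}\) is the pullback of a K\"ahler form on the product of \(\PP^{N}\) and a disc. Outside \(E\) the form \(\ddc\log|s_{F}|^{2}\) equals the curvature \(\beta\) of \(\OO(-F)\). By relative ampleness we may choose the metric so that \(\theta+\eta_{0}\beta>0\) for some \(\eta_{0}>0\). Then \(\theta+\eta\beta>0\) for \(0<\eta\leq\eta_{0}\). Put \(\ell_{k}=\log|s_{k}|^{2}\). The form
\[
\Omega=\theta+\eta_{0}\beta+\tfrac{i}{2\pi}\sum_{k}\partial\ell_{k}\wedge\bar\partial\ell_{k}
\]
is a smooth positive definite hermitian form on \(T_{W}(-\log E)\).

The kernel of \(dt/t\) is a subbundle of \(T_{W}(-\log E)\). It restricts to the tangent bundle of \(Y_{t}\), and its determinant is dual to \(\omega_{W}(E)\). Since \((Y,Y_{0})\) is log canonical, each \(\sigma_{j}\otimes(dt/t)^{m}\) pulls back to a regular section of \(\omega_{W}(E)^{m}\). Hence
\begin{equation}\label{eq.lc}
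\mu_{t}\leq C\,\Omega^{n}\quad\text{on }Y_{t}.
\end{equation}

Fix \(\eta\in(0,\eta_{0}]\) and put \(w=\eta\log|s_{F}|^{2}+\kappa\sum_{k}|s_{k}|^{2\eta}\) with \(\kappa>0\). Outside \(E\),
\[
\ddc|s_{k}|^{2\eta}=|s_{k}|^{2\eta}\bigl(\eta^{2}\tfrac{i}{2\pi}\partial\ell_{k}\wedge\bar\partial\ell_{k}+\eta\,\ddc\ell_{k}\bigr).
\]
The forms \(\ddc\ell_{k}\) extend smoothly to \(W\). For small \(\kappa\) their contribution to \(\ddc w\) is therefore absorbed by \(\frac12(\theta+\eta\beta)\). Since \(|s_{k}|\geq c|t|\), we obtain \(\theta+\ddc w\geq c_{\eta}|t|^{2\eta}\Omega\). By \eqref{eq.lc}, the form \(\alpha+\ddc w\) is positive on \(Y_{t}\) and satisfies
\[
(\alpha+\ddc w)^{n}\geq c'_{\eta}|t|^{2n\eta}\mu_{t}.
\]
Let \(y\in Y_{t}\) be a minimum point of \(u_{t}-w\). There \(\ddc u_{t}\geq\ddc w\), and \eqref{eq.MA} gives \(u_{t}(y)\geq2n\eta\log|t|-C_{\eta}\). We have \(|s_{F}|\geq c|t|^{b}\) for an integer \(b\) independent of \(\eta\). So on \(Y_{t}\),
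\[
u_{t}\geq u_{t}(y)+w-w(y)\geq2(n+b)\eta\log|t|-C'_{\eta}.
\]
Now choose \(\eta\) with \(2(n+b)\eta\leq\varepsilon\).
\end{proof}

\begin{cor}\label{cor.lelong}
If \(e\) generates \(\langle L\rangle\) at \(0\), then its K\"ahler--Einstein norm satisfies \(\log\|e\|_{t}=o(\log|t|)\) as \(t\to0\).
\end{cor}
\begin{proof}
The Fubini--Study metric induces a continuous metric on \(\langle L\rangle\). Both \(\alpha\) and \(\alpha+\ddc u_{t}\) are positive on \(Y_{t}\). By \eqref{eq.change} the logarithms of the two norms differ by at most \(C\sup|u_{t}|\), and Lemma \ref{lem.u} applies.
\end{proof}

\begin{prop}\label{prop.klt}
If \(\WP\leq C\,i\,dt\wedge d\bar t\) near \(0\), then \(Y_{0}\) is normal and klt.
\end{prop}
\begin{proof}
Let \(G(t)\) be the Gram matrix of \(\sigma_{0},\dots,\sigma_{N}\) for the metric
\[
\|\sigma\|_{t}^{2}=\int_{Y_{t}}|\sigma|^{2}\nu_{t}^{1-m}=\int_{Y_{t}}e^{-(m-1)u_{t}}|\sigma|^{2}\mu_{t}^{1-m}.
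\]
The \(\sigma_{j}\) are linearly independent on the reduced scheme \(Y_{0}\). Restrict the integral to a relatively compact open subset of the smooth locus of \(g\) which meets every component of \(Y_{0}\). Lemma \ref{lem.u} (i) then shows that
\begin{equation}\label{eq.low}
G(t)\geq c\cdot\mathrm{id}.
\end{equation}
Moreover \(\tr G(t)=\int e^{-(m-1)u_{t}}\mu_{t}=\int e^{-mu_{t}}\nu_{t}\). The two parts of Lemma \ref{lem.u} give, for every \(\varepsilon>0\),
\begin{equation}\label{eq.tr}
c\int_{Y_{t}}\mu_{t}\leq\tr G(t)\leq C_{\varepsilon}|t|^{-m\varepsilon}.
\end{equation}
Hence \(\psi=-\log\det G\) is \(o(\log|t|)\).

Let \(\sigma=\sum a_{j}\sigma_{j}\) have \(\|\sigma\|_{t}=1\). By \eqref{eq.low} we have \(\sum|a_{j}|^{2}\leq C\). The Cauchy--Schwarz inequality and Lemma \ref{lem.u} (ii) with \(\varepsilon=1/m\) give
\[
|\sigma|^{2}/\nu_{t}^{m}\leq Ce^{-mu_{t}}\leq C|t|^{-1}.
\]
By assumption and \eqref{eq.three}, \(\|A\|\) is bounded. Summing \eqref{eq.bern} over an orthonormal basis we get
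\[
0\leq\frac{\partial^{2}\psi}{\partial t\,\partial\bar t}=\tr\Theta\leq C|t|^{-1}.
\]
The function \(|t|^{-1}\) is locally in \(L^{3/2}\), so the logarithmic potential of \(\tr\Theta\) on a small disc is bounded. Thus \(\psi\) is the sum of a bounded function and a harmonic function on the punctured disc. The harmonic function is \(o(\log|t|)\), so its singularity is removable. It follows that \(\det G\) is bounded.

By \eqref{eq.low} all eigenvalues of \(G\) are then bounded, and by \eqref{eq.tr} so is \(\int_{Y_{t}}\mu_{t}\). Fatou's lemma shows that \(\mu_{0}\) has finite mass on the smooth locus of \(Y_{0}\). At a normal crossing point \(xy=0\), a generator of the dualising sheaf has a simple pole along the double locus on each branch, and \(\mu_{0}\) is not integrable there. So \(Y_{0}\) is regular in codimension one. Being \(S_{2}\), it is normal. On a log resolution of \(Y_{0}\), integrability of \(\mu_{0}\) says that all discrepancies are greater than \(-1\).
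\end{proof}

\begin{rem}
For Calabi--Yau manifolds, mild singularities of the limit correspond to finite Weil--Petersson distance; see C.-L.\ Wang \cite{Wan} and V.\ Tosatti \cite{Tos}. Finite distance would not suffice in Proposition \ref{prop.klt}, since nodal curves lie at finite distance in the moduli space of curves.
\end{rem}

\section{The main theorem}\label{sec.main}

\begin{thm}\label{thm.main}
Let \(S\) be a smooth variety, \(Z\subset S\) a closed subset of codimension at least two, and \(f^{\circ}\colon X^{\circ}\to S^{\circ}=S\setminus Z\) a family of canonically polarised manifolds of dimension \(n\). Then:
\begin{enumerate}
\item \(f^{\circ}\) extends uniquely to a stable family \(f\colon X\to S\).
\item All fibres of \(f\) are normal and klt.
\item If \(n\leq2\), then \(f\) is smooth.
\end{enumerate}
\end{thm}

We first extend the metric, then the map to the coarse moduli space, and then the family. The notation of the theorem is kept throughout. For \(m\geq1\) the line bundle \(\langle\omega_{X^{\circ}/S^{\circ}}^{m}\rangle\) extends uniquely to a line bundle \(\Lambda_{m}\) on \(S\), because \(S\) is smooth.

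\begin{lem}\label{lem.bound}
Let \(z\in Z\).
\begin{enumerate}
\item The form \(\WP\) on \(S^{\circ}\) is bounded near \(z\).
\item If \(e\) generates \(\Lambda_{m}\) at \(z\), then the logarithm of its K\"ahler--Einstein norm is bounded near \(z\).
\end{enumerate}
\end{lem}
\begin{proof}
(i) Identify a neighbourhood of \(z\) with the ball \(|s|<2\) in \(\CC^{d}\). Let \(s\notin Z\) with \(|s|<1\). Since \(\dim Z\leq d-2\), the directions of the lines through \(s\) which meet \(Z\) form a set of measure zero in \(\PP^{d-1}\). So for a dense set of unit vectors \(\zeta\), the disc \(\{s+t\zeta:|t|<1\}\) lies in \(S^{\circ}\). Proposition \ref{prop.schwarz} bounds the value of \(\WP\) on such \(\zeta\) by a constant depending only on \(n\) and \(v\). By continuity the bound holds for all unit vectors.

(ii) The function \(\varphi=-\log\|e\|^{2}\) satisfies \(\ddc\varphi=m^{n+1}\WP\) outside \(Z\). By (i), both \(\varphi\) and \(C|s|^{2}-\varphi\) are plurisubharmonic there for large \(C\). Plurisubharmonic functions extend across analytic subsets of codimension at least two. So both functions are bounded from above near \(z\).
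\end{proof}

\begin{prop}\label{prop.coarse}
The moduli map \(S^{\circ}\to M\) extends to a morphism \(S\to M\).
\end{prop}
\begin{proof}
There is a finite surjective morphism \(M'\to\MM\) from a scheme \cite[16.6]{LMB}, and \(M'\) is projective since it is finite over \(M\). Choose a component of \(S^{\circ}\times_{\MM}M'\) which dominates \(S^{\circ}\). Normalise the closure of its image in \(S\times M'\) in the function field of this component, and resolve the singularities. We obtain a smooth variety \(T\), a projective surjective morphism \(q\colon T\to S\) and a stable family \(Y\to T\) which agrees with the pullback of \(X^{\circ}\) over a dense open subset. By separatedness the two families agree over \(q^{-1}(S^{\circ})\).

Choose \(m\geq2\) such that \(L=\omega_{Y/T}^{[m]}\) is invertible, relatively very ample and without higher cohomology on the fibres. Base change identifies \(\langle L\rangle\) with \(q^{*}\Lambda_{m}\) over \(q^{-1}(S^{\circ})\), and this identification preserves the K\"ahler--Einstein metrics. We claim that it has neither zeros nor poles on \(T\).

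Let \(D\subset q^{-1}(Z)\) be a prime divisor. Choose a smooth locally closed curve \(B\subset T\) which meets \(q^{-1}(Z)\) only in a general point \(0\) of \(D\), and transversally there. Let \(e_{T}\) and \(e\) be generators of \(\langle L\rangle\) at \(0\) and of \(\Lambda_{m}\) at \(q(0)\). On \(B\) we have \(e_{T}=t^{k}\cdot\text{unit}\cdot q^{*}e\), where \(k\) is the order of the identification along \(D\). By Lemma \ref{lem.bound} (ii),
\[
\log\|e_{T}\|_{t}=k\log|t|+O(1).
\]
Corollary \ref{cor.lelong}, applied to the restriction of \(Y\) to \(B\), gives \(k=0\). Hence \(\langle L\rangle\cong q^{*}\Lambda_{m}\).

In particular \(\langle L\rangle\) has degree zero on every complete curve in a fibre of \(q\). By Theorem \ref{thm.moduli} (ii) the map \(T\to M\) contracts these curves, so every fibre of \(q\) has finite image in \(M\). The image of \(T\) in \(S\times M\) is the closure of the graph of \(S^{\circ}\to M\). We have shown that it is finite over \(S\). It is also birational to the normal variety \(S\), and hence isomorphic to \(S\).
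\end{proof}

The next argument is that of the purity lemma of Abramovich and Vistoli \cite[2.4.1]{AV}.

\begin{lem}\label{lem.lift}
The map \(S^{\circ}\to\MM\) extends to \(S\).
\end{lem}
\begin{proof}
By separatedness, extensions are unique up to a unique isomorphism. The problem is therefore local on \(S\) in the \'etale topology. \'Etale locally over \(M\), the stack \(\MM\) has the form \([\Spec R/\Gamma]\) with \(\Gamma\) a finite group \cite[2.2.3]{AV}. By Proposition \ref{prop.coarse} we may thus assume that \(S^{\circ}\) maps to such a quotient. The map is given by a \(\Gamma\)-torsor \(P^{\circ}\to S^{\circ}\) and an equivariant morphism \(P^{\circ}\to\Spec R\). By the Zariski--Nagata theorem the torsor extends to a torsor \(P\to S\). The morphism to \(\Spec R\) extends since \(P\) is normal and \(P\setminus P^{\circ}\) has codimension at least two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
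Lemma \ref{lem.lift} and separatedness give (i). For (ii), let \(z\in Z\) and choose a smooth locally closed curve \(B\subset S\) with \(B\cap Z=\{z\}\). By Lemma \ref{lem.bound} (i), Proposition \ref{prop.klt} applies to the restriction of \(f\) to \(B\).

A normal curve is smooth, so for (iii) we may assume \(n=2\). Let \(x\in X_{z}\) and let \(r\) be the Cartier index of \(K_{X/S}\) at \(x\). On a neighbourhood of \(x\), a trivialisation of \(\omega_{X/S}^{[r]}\) defines a cyclic cover \(\tilde X\) of degree \(r\). The sheaves \(\omega_{X/S}^{[i]}\) are flat and commute with base change. Hence \(r\) is also the index of \(K_{X_{z}}\) at \(x\), the cover \(\tilde X\) is flat over \(S\), and \(\tilde X_{z}\) is the index one cover of \(X_{z}\). In particular there is a single point \(\tilde x\) over \(x\). By (ii) it is a smooth point or a rational double point of \(\tilde X_{z}\); see \cite[5.21]{KM}. Over \(S^{\circ}\) the covering group acts freely and \(\tilde X\to S\) is smooth.

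Suppose \(\tilde x\) is a rational double point. Then \(\tilde X\) is locally a hypersurface \(\Phi=0\) in \(\CC^{3}\times S\). The critical locus of \(\tilde X\to S\) is defined by \(\Phi\) and its three partial derivatives along \(\CC^{3}\), so it has dimension at least \(\dim S-1\) at \(\tilde x\). It is finite over \(S\) near \(\tilde x\) and it maps into \(Z\). This is a contradiction.

So \(\tilde X\to S\) is smooth at \(\tilde x\). The covering group fixes \(\tilde x\) and acts over \(S\). Its fixed locus is smooth, with tangent space the invariant part of \(T_{\tilde x}\tilde X\), and this part maps onto \(T_{z}S\). Hence there are fixed points over \(S^{\circ}\). Thus \(r=1\) and \(f\) is smooth at \(x\).
\end{proof}

Corollary \ref{cor.A} is the case \(n=2\).

\begin{rem}
It is not enough to assume that the given family is stable. The stack of stable curves of genus at least two receives maps from \(\PP^{1}\) with non-constant moduli. The composite of such a map with \(\mathbb{A}^{2}\setminus\{0\}\to\PP^{1}\) does not extend to the origin.
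\end{rem}

\section{An application to simultaneous resolution}\label{sec.app}
We now apply Theorem \ref{thm.main} to deformations of singularities. Let \((V,0)\) be a normal complex analytic germ of dimension \(n\geq2\) with an isolated singular point. A \emph{deformation} of \(V\) is a flat map of germs \(h\colon(\VV,0)\to(S,0)\) with central fibre \(V\). Its critical locus is finite over \(S\), and the image \(\Delta\subset S\) is the \emph{discriminant}.

Suppose first that
\begin{equation}\label{eq.hyp}
(S,0)=(\CC^{2},0)\quad\text{and}\quad\Delta=\{0\}.
\end{equation}
Then \(\VV\) is normal and \(h\) is smooth outside the point \(0\). We embed \(h\) in a projective family by the method E.\ Looijenga used for one-parameter smoothings \cite{Loo}. The first step is the usual homotopy argument for finite determinacy. Let \(\mm\) be the maximal ideal of \(\OO=\OO_{\VV,0}\).

\begin{lem}\label{lem.det}
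Assume \eqref{eq.hyp}. There is an integer \(N\) such that every map \(h'\colon(\VV,0)\to(\CC^{2},0)\) with \(h'\equiv h\) modulo \(\mm^{N}\) is the composite of an automorphism of \((\VV,0)\) with \(h\).
\end{lem}
\begin{proof}
Let \(\mathcal{T}\) be the module of derivations of \(\OO\). The map \(dh\colon\mathcal{T}\to\OO^{2}\) is surjective outside \(0\), so its image contains \(\mm^{a}\OO^{2}\) for some \(a\). Put \(N=a+2\), \(\delta=h'-h\) and \(h_{\tau}=h+\tau\delta\). Then \(d\delta(\mathcal{T})\subset\mm^{a+1}\OO^{2}\). Extend scalars to the local ring of \(\VV\times\CC\) at a point \((0,\tau_{0})\). By Nakayama's lemma the image of \(dh_{\tau}\) contains \(\mm^{a}\OO^{2}\). Hence \(\delta=-dh_{\tau}(\xi)\) for some \(\xi\in\mm^{2}\mathcal{T}\) depending holomorphically on \(\tau\). The flow of \(\partial/\partial\tau+\xi\) preserves \(\{0\}\times\CC\) and the map \(h_{\tau}\). So the isomorphism class of \(h_{\tau}\) over \(\CC^{2}\) is locally constant in \(\tau\), and therefore constant.
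\end{proof}

\begin{prop}\label{prop.glob}
Assume \eqref{eq.hyp}. There are an affine open neighbourhood \(U\) of \(0\) in \(\mathbb{A}^{2}\), a flat projective morphism \(f\colon X\to U\) with connected fibres, and a point \(x\in X_{0}\) such that:
\begin{enumerate}
\item The germ of \(f\) at \(x\) is isomorphic to \(h\), and \(f\) is smooth outside \(x\).
\item For some very ample line bundle \(H\) on \(X\), the sheaf \(\omega_{X/U}\otimes H^{-1}\) is globally generated on \(X\setminus\{x\}\).
\end{enumerate}
\end{prop}
\begin{proof}
An isolated singularity is algebraic by M.\ Artin's theorem \cite[3.8]{Ar69}. After compactifying and resolving, we get a normal projective variety \(P\) with a point \(x\) such that \((P,x)\cong(\VV,0)\) and \(P\setminus\{x\}\) is smooth. Let \(H\) be very ample on \(P\), and take \(N\) from Lemma \ref{lem.det}. Choose \(k\) so large that \(\omega_{P}\otimes H^{2k-1}\) and \(\mm_{x}^{N}H^{k}\) are globally generated and the sections of \(H^{k}\) map onto \(H^{k}/\mm_{x}^{N}H^{k}\).

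Fix a section \(\tau_{0}\) of \(H^{k}\) with \(\tau_{0}(x)\neq0\). Let \(\tau_{1},\tau_{2}\) be general among the sections with \((\tau_{1}/\tau_{0},\tau_{2}/\tau_{0})\equiv h\) modulo \(\mm^{N}\). By Bertini's theorem their divisors meet transversally outside \(x\). Put
\[
X=\{\tau_{1}=s_{1}\tau_{0},\ \tau_{2}=s_{2}\tau_{0}\}\subset P\times\mathbb{A}^{2}.
\]
The fibres over \(\mathbb{A}^{2}\) are connected, as intersections of two ample divisors in \(P\). By Lemma \ref{lem.det} the germ of \(X\to\mathbb{A}^{2}\) at \(x=(x,0)\) is isomorphic to \(h\). So \(x\) is an isolated point of the non-smooth locus, and it is the only point of this locus in \(X_{0}\). Shrinking the base gives (i). By adjunction \(\omega_{X/U}\) is the pullback of \(\omega_{P}\otimes H^{2k}\) outside \(x\), which gives (ii).
\end{proof}

\begin{thm}\label{thm.local}
Let \(h\colon\VV\to S\) be a deformation of a normal isolated singularity of dimension \(n\geq2\) which satisfies \eqref{eq.hyp}. Then:
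\begin{enumerate}
\item The canonical algebra \(\bigoplus_{m\geq0}\omega_{\VV}^{[m]}\) is finitely generated. Its \(\Proj\) is a small modification \(\pi\colon\VV^{c}\to\VV\).
\item \(\VV^{c}\) is flat over \(S\), and its central fibre is normal, klt and birational to \(V\).
\item If \(n=2\), then \(\VV^{c}\to S\) is smooth and \(V\) is a rational singularity.
\end{enumerate}
\end{thm}
\begin{proof}
Take \(f\colon X\to U\) from Proposition \ref{prop.glob}. Its restriction \(X^{\circ}\) to \(U\setminus\{0\}\) is a family of canonically polarised manifolds. Let \(X^{c}\to U\) be the stable extension given by Theorem \ref{thm.main}. Its fibres are normal, so \(X^{c}\) is normal and \(X^{c}_{0}\) is irreducible.

The complement of \(X^{\circ}\) has codimension two in \(X\) and in \(X^{c}\). Hence \(X\setminus\{x\}\) and \(X^{c}\) have the same \(m\)-canonical forms. For sufficiently divisible \(m\) these forms embed \(X^{c}\) in a projective space over \(U\). By Proposition \ref{prop.glob} (ii) they also define an immersion of \(X\setminus\{x\}\). So the identity of \(X^{\circ}\) extends to an open immersion \(X\setminus\{x\}\to X^{c}\).

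Consider the closure of its graph in \(X\times_{U}X^{c}\). The added points lie in \(\{x\}\times X^{c}\), so the projection to \(X^{c}\) has at most two points in each fibre. This projection is thus finite and birational, and hence an isomorphism. We get a projective morphism \(\pi\colon X^{c}\to X\) which is an isomorphism over \(X\setminus\{x\}\). The fibre \(\pi^{-1}(x)\) is a proper closed subset of \(X_{0}^{c}\). Therefore \(\pi\) is small and \(\pi_{*}\omega_{X^{c}}^{[m]}=\omega_{X}^{[m]}\) for all \(m\). Since \(K_{X^{c}}\) is \(\mathbb{Q}\)-Cartier and \(\pi\)-ample, (i) and (ii) follow by passing to the germ at \(x\).

If \(n=2\), then \(X^{c}\to U\) is smooth by Theorem \ref{thm.main} (iii), and \(X_{0}^{c}\to X_{0}\) is a resolution. The two flat families have the same general fibre, so \(\chi(\OO_{X_{0}})=\chi(\OO_{X_{0}^{c}})\). The difference of these numbers is the geometric genus of \(V\).
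\end{proof}

\begin{rem}
J.\ Koll\'ar conjectured that the canonical algebra is finitely generated for every one-parameter smoothing of a rational surface singularity \cite[6.2.1]{Kol91}. H.\ Park and D.\ Shin have recently given counterexamples \cite{PS}. Theorem \ref{thm.local} (i) makes no assumption on the type of the singularity and derives finite generation from the size of the discriminant.
\end{rem}

We turn to surfaces and a base of arbitrary dimension. A \emph{simultaneous resolution} of \(\VV\to S\) is a proper map \(\tilde\VV\to\VV\) such that \(\tilde\VV\) is smooth over \(S\) and gives the minimal resolution of each fibre.

Suppose \(V\) is rational and its minimal resolution \(\tilde V\) has no \((-2)\)-curves. Then blowing down identifies the miniversal base space of \(\tilde V\) with a smooth closed subspace \(S_{\mathrm{Art}}\) of the miniversal base space of \(V\), the \emph{Artin component}. A deformation of \(V\) has a simultaneous resolution if and only if its classifying map factors through \(S_{\mathrm{Art}}\). This combines Artin's theorem \cite{Ar74} with J.\ Lipman's theorem that blowing down is injective in this case \cite{Lip}. T.\ S.\ Gustavsen and R.\ Ile give a proof of the latter by blowing up the canonical module \cite[5.7]{GI}.

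\begin{thm}\label{thm.surf}
Let \(V\) be a normal surface singularity which is not smooth.
\begin{enumerate}
\item Suppose \(h\colon\VV\to S\) is a deformation of \(V\) over a smooth germ whose discriminant has codimension at least two. Then \(V\) is rational, its minimal resolution has no \((-2)\)-curves, and \(h\) has a simultaneous resolution without base change.
\item Conversely, if \(V\) is rational without \((-2)\)-curves, then the discriminant has codimension at least two in \(S_{\mathrm{Art}}\).
\end{enumerate}
\end{thm}
\begin{proof}
(i) Identify \(S\) with \((\CC^{d},0)\). A general plane \(\Pi\) through \(0\) meets \(\Delta\) only in \(0\), so Theorem \ref{thm.local} applies to the restriction of \(h\) to \(\Pi\). It shows that \(V\) is rational. It also gives a resolution of \(V\) whose canonical class is positive on all exceptional curves. This resolution is the minimal one, and it has no \((-2)\)-curves. Moreover \(h\) has a simultaneous resolution over \(\Pi\). Fix a classifying map for \(h\). The preimage of \(S_{\mathrm{Art}}\) is a closed subspace of \(S\) which contains all general planes through \(0\). Since \(S\) is smooth, this preimage equals \(S\).

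(ii) This is contained in Wahl's work \cite{Wah}; we include the argument. Let \(\tilde\VV\to S_{\mathrm{Art}}\) be the simultaneous resolution. The Kodaira--Spencer map \(T_{s}S_{\mathrm{Art}}\to H^{1}(\tilde\VV_{s},T_{\tilde\VV_{s}})\) is surjective for \(s=0\). The targets are the fibres of a coherent sheaf, because the exceptional sets are curves. So the map is surjective for all \(s\) near \(0\).

An exceptional curve \(E\subset\tilde\VV_{s}\) is smooth and rational. The canonical class is ample on the exceptional set for \(s=0\), and hence for small \(s\). Thus \(E^{2}\leq-3\) and \(h^{1}(E,N_{E})\geq2\). The map \(H^{1}(T_{\tilde\VV_{s}})\to H^{1}(E,N_{E})\) is surjective. Therefore the tangent vectors along which \(E\) deforms lie in a subspace of codimension at least two. At a general point of a component of the discriminant, the exceptional curves deform along that component. Hence the component has codimension at least two.
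\end{proof}

\begin{cor}\label{cor.pure}
Let \(f\colon X\to S\) be a flat proper family of normal surfaces over a smooth variety, with smooth general fibre. If \(K_{X/S}\) is \(\mathbb{Q}\)-Cartier, in particular if the fibres are Gorenstein, then the set of points of \(S\) with singular fibre is empty or of pure codimension one.
\end{cor}
\begin{proof}
Otherwise choose a general point of a component of higher codimension, and a singular point of the fibre over it. Theorem \ref{thm.surf} gives a simultaneous resolution of the germ of \(f\) at this point. It is an isomorphism in codimension one, so its canonical class is the pullback of \(K_{X}\) and has degree zero on the exceptional curves. But there are no \((-2)\)-curves.
\end{proof}

\begin{ex}[The Grassmannian]\label{ex.grass}
Let \(\VV\subset\bigwedge^{2}\CC^{5}\) be the cone of decomposable bivectors. It is Gorenstein of dimension \(7\). A non-zero alternating form on \(\CC^{5}\), viewed as a linear function on \(\VV\), has a critical point at \(e_{1}\wedge e_{2}\neq0\) exactly when \(e_{1}\) and \(e_{2}\) lie in its kernel. It then has rank two. The forms of rank two have codimension three in \(\PP^{9}\), so a general pencil contains none of them. Such a pencil defines a flat map \(h\colon\VV\to\CC^{2}\) which is smooth outside the vertex. The central fibre has dimension \(5\) and embedding dimension \(8\).

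Let \(X\to U\) be the family given by Proposition \ref{prop.glob}. As \(K_{X}\) is Cartier, the small morphism \(X^{c}\to X\) in the proof of Theorem \ref{thm.local} is an isomorphism. So the unique stable extension of the smooth family over \(U\setminus\{0\}\) has a singular fibre. Taking products with a fixed curve of genus two shows that the conclusion of Theorem \ref{thm.main} (iii) fails for every \(n\geq5\).
\end{ex}

\begin{thebibliography}{99}
\bibitem{AV} D. Abramovich and A. Vistoli, \emph{Compactifying the space of stable maps}, J. Amer. Math. Soc. \textbf{15} (2002), 27--75.
\bibitem{Ar69} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969), 23--58.
\bibitem{Ar74} M. Artin, \emph{Algebraic construction of Brieskorn's resolutions}, J. Algebra \textbf{29} (1974), 330--348.
\bibitem{Be} B. Berndtsson, \emph{Strict and non strict positivity of direct image bundles}, Math. Z. \textbf{269} (2011), 1201--1218.
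\bibitem{Dem} J.-P. Demailly, \emph{Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials}, Algebraic geometry, Santa Cruz 1995, Proc. Sympos. Pure Math. \textbf{62}, Part 2, Amer. Math. Soc., 1997, 285--360.
\bibitem{DLSZ} Y. Deng, S. Lu, R. Sun and K. Zuo, \emph{Picard theorems for moduli spaces of polarized varieties}, Math. Ann. \textbf{390} (2024).
\bibitem{DGG} E. Di Nezza, V. Guedj and H. Guenancia, \emph{Families of singular K\"ahler--Einstein metrics}, J. Eur. Math. Soc. \textbf{25} (2023), 2697--2762.
\bibitem{Fuj} O. Fujino, \emph{Semipositivity theorems for moduli problems}, Ann. of Math. (2) \textbf{187} (2018), 639--665.
\bibitem{Gro} A. Grothendieck, \emph{Un th\'eor\`eme sur les homomorphismes de sch\'emas ab\'eliens}, Invent. Math. \textbf{2} (1966), 59--78.
\bibitem{GI} T. S. Gustavsen and R. Ile, \emph{Deformations of rational surface singularities and reflexive modules with an application to flops}, Adv. Math. \textbf{340} (2018), 1108--1140.
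\bibitem{dJO} A. J. de Jong and F. Oort, \emph{On extending families of curves}, J. Algebraic Geom. \textbf{6} (1997), 545--562.
\bibitem{Kol91} J. Koll\'ar, \emph{Flips, flops, minimal models, etc.}, Surveys in Differential Geometry \textbf{1} (1991), 113--199.
\bibitem{Kol23} J. Koll\'ar, \emph{Families of varieties of general type}, Cambridge Tracts in Math. \textbf{231}, Cambridge Univ. Press, 2023.
\bibitem{KM} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. \textbf{134}, Cambridge Univ. Press, 1998.
\bibitem{LMB} G. Laumon and L. Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.
\bibitem{Lip} J. Lipman, \emph{Double point resolutions of deformations of rational singularities}, Compositio Math. \textbf{38} (1979), 37--43.
\bibitem{Loo} E. Looijenga, \emph{Riemann--Roch and smoothings of singularities}, Topology \textbf{25} (1986), 293--302.
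\bibitem{MB} L. Moret-Bailly, \emph{Un th\'eor\`eme de puret\'e pour les familles de courbes lisses}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{300} (1985), 489--492.
\bibitem{Mor} A. Moriwaki, \emph{The continuity of Deligne's pairing}, Internat. Math. Res. Notices (1999), no. 19, 1057--1066.
\bibitem{PS} H. Park and D. Shin, \emph{Smoothing components of normal surface singularities and Koll\'ar's conjecture}, arXiv:2612.16025.
\bibitem{PX} Zs. Patakfalvi and C. Xu, \emph{Ampleness of the CM line bundle on the moduli space of canonically polarized varieties}, Algebr. Geom. \textbf{4} (2017), 29--39.
\bibitem{Sch} G. Schumacher, \emph{Positivity of relative canonical bundles and applications}, Invent. Math. \textbf{190} (2012), 1--56.
\bibitem{SSW} J. Song, J. Sturm and X. Wang, \emph{Continuity of the Weil--Petersson potential}, preprint, 2020.
\bibitem{TY} W.-K. To and S.-K. Yeung, \emph{Finsler metrics and Kobayashi hyperbolicity of the moduli spaces of canonically polarized manifolds}, Ann. of Math. (2) \textbf{181} (2015), 547--586.
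\bibitem{Tos} V. Tosatti, \emph{Families of Calabi--Yau manifolds and canonical singularities}, Int. Math. Res. Not. (2015), no. 20, 10586--10594.
\bibitem{VZ} E. Viehweg and K. Zuo, \emph{On the Brody hyperbolicity of moduli spaces for canonically polarized manifolds}, Duke Math. J. \textbf{118} (2003), 103--150.
\bibitem{Wah} J. Wahl, \emph{Simultaneous resolution and discriminantal loci}, Duke Math. J. \textbf{46} (1979), 341--375.
\bibitem{Wan} C.-L. Wang, \emph{On the incompleteness of the Weil--Petersson metric along degenerations of Calabi--Yau manifolds}, Math. Res. Lett. \textbf{4} (1997), 157--171.
\bibitem{Zh} S. Zhang, \emph{Heights and reductions of semi-stable varieties}, Compositio Math. \textbf{104} (1996), 77--105.
\end{thebibliography}
\end{document}
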